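\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{utt}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lm}{Lemma}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{ex}{Example}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\PP{{\mathbb P}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\K{{\mathcal K}}
\def\I{{\mathcal I}}
\def\C{{\mathcal C}}
\def\CH{{\rm CH}}
\def\Aff{{\rm Aff}}
\def\La{{\textstyle\bigwedge}}
\title{On the Chow ring of a tropical manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
{\footnotesize
The ring of tropical cycles modulo rational equivalence is computed for compact tropical manifolds.
It is a ring of classes of cocycles with values in the exterior algebra of affine functions,
and the intersection of cycles corresponds to the product of cocycles.
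The exterior algebra is taken over $\Z$.
The real constants generate an ideal in it, and this ideal governs the homologically trivial cycles.
We deduce the tropical versions of the conjectures of Bloch--Beilinson and Beauville.
For abelian varieties and smooth projective varieties we prove the tropical Voevodsky conjecture
and the tropical Roitman theorem.
}

\paragraph{1. Introduction.}
Let $X$ be a compact connected tropical manifold of dimension $n$, possibly with a boundary at infinity.
Tropical abelian varieties, closed integral affine manifolds and smooth projective tropical varieties are examples.
A \emph{tropical cycle} in $X$ is a balanced polyhedral complex with rational slopes and integer weights.
The cycles of dimension $p$ modulo rational equivalence form the \emph{Chow group} $\CH_p(X)=\CH^{n-p}(X)$.

Let $\Aff$ be the sheaf of affine functions with integer slopes and real constant terms.
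Let $\K^k$ be the quotient of $\La^k\Aff$ by the germs that vanish on all adjacent $n$-dimensional cells.
Our main result is an isomorphism of rings
\begin{equation}\label{main}
\bigoplus_k\CH^k(X)\;\cong\;\bigoplus_k H^k(X,\K^k).
\end{equation}
The left side involves all cycles and all families of cycles.
The right side is computed from any single cell decomposition of $X$.

Exterior powers are taken over $\Z$, so for $j\geq1$ the group $\La^j\R$ is a $\Q$-vector space of infinite dimension.
The quotient of $\K^k$ by the ideal of constants is the sheaf $\Omega^k$ of integer tropical forms \cite{IKMZ}.
Under this quotient (\ref{main}) turns into the usual cycle class map $\CH^k(X)\to H^k(X,\Omega^k)$.
The image of that map was studied in \cite{MZ2,JRS,AP2}. Our subject is its kernel.

To our knowledge, the Chow groups were known for curves and in codimension one \cite{MZ1,JRS},
and in situations that reduce to fans \cite{FS,AHR,AP1}.
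In other cases there were invariants that detect nontrivial cycles \cite{Zh,ACM},
but no general criterion for triviality.
A cycle $Z$ is called \emph{smash-nilpotent} if $m!\,Z^{\times m}$ is rationally trivial in $X^m$ for all large $m$.
Corradini \cite{Co} proved that algebraically trivial cycles disjoint from the boundary are smash-nilpotent.
Following Voevodsky \cite{Vo}, she conjectured for varieties without boundary
that the smash-nilpotent cycles are exactly the numerically trivial ones.
She also raised the weaker conjecture that homologically trivial cycles are smash-nilpotent,
and asked for a tropical Roitman theorem.

From (\ref{main}) we obtain the weaker conjecture for every $X$.
We obtain the full conjecture and the Roitman theorem for abelian varieties and projective manifolds.
Without a polarization the full conjecture is false (Example \ref{ex2}).
The powers of the ideal of constants give a filtration with the properties
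that Bloch and Beilinson predicted for algebraic varieties (see \cite{Ja}).
Singular and noncompact varieties are not considered.

The starting point is Kazarnovskii's paper \cite{K}.
There tropical varieties in a vector space appear, after Khovanskii,
as cocycles with values in the exterior algebra, the value on a cell being tangent to that cell.
We enlarge the exterior algebra so that it records the position of a cell as well as its direction.
Then we show that tangent chains suffice to compute the homology.
Several other ideas are borrowed.
The model for (\ref{main}) is the Bloch--Quillen formula \cite{Qu}.
Links between $K$-theory and tropical cohomology of algebraic varieties were found by Liu \cite{Liu} and Mikami \cite{Mk}.
Our admissible chains are a discrete version of $\delta$-forms \cite{GK}, as described by Mihatsch \cite{Mh}.
Proposition \ref{fan} is a form of the Deligne resolution of Amini and Piquerez \cite{AP3}.
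The complex (\ref{koszul}) is parallel to the invariants of Green and Griffiths \cite{GG}.

The definitions and the theorems are collected in \S 2, and the proofs occupy \S\S 3--7.
We first show what the results say about tori.
Let $N$ be a lattice. In the algebra $\La(N\oplus\R)$ write $\langle t\rangle$ for the element given by $t\in\R$.
For a point $x=\sum t_an_a$ of $N_\R=N\otimes\R$, where $n_a\in N$, put
\[
e^x=\exp\Big(\sum n_a\wedge\langle t_a\rangle\Big)=\prod\big(1+n_a\wedge\langle t_a\rangle\big).
\]
The algebra has no torsion, so $e^x$ is well defined, and $e^{x+x'}=e^x\wedge e^{x'}$.
For a torus $X=N_\R/\Gamma$, Theorem \ref{thm1} below reads
\[
\CH_p(X)=H_p\Big(\Gamma,\ \bigoplus_j\La^{p+j}N\otimes\La^j\R\Big),
\]
where $\gamma\in\Gamma$ acts as multiplication by $e^\gamma$. The class of a point $x$ is $e^x$.

\begin{ex}
For $X=\R^2/\Z^2$ we get $\CH_0(X)=\Z\oplus(\R/\Z)^2\oplus\La^2(\R/\Q)$.
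The alternating sum of the vertices of the rectangle $[0,a]\times[0,b]$ has class $\pm\langle a\rangle\wedge\langle b\rangle$.
It is rationally trivial if and only if $1,a,b$ are linearly dependent over $\Q$.
If $Z$ is the sum of $r$ such cycles with general sides, then $Z^{\times r}$ has infinite order.
So the order of nilpotence is not bounded in terms of $X$.
\end{ex}

\begin{ex}\label{ex2}
Let $N=\Z^2$ and let $\Gamma$ be generated by $\gamma_1=(1,0)$ and $\gamma_2=(a,b)$,
where $1,a,b$ are independent over $\Q$.
The tropical homology class $\gamma_1\otimes n_1+\gamma_2\otimes n_2\in\Gamma\otimes N$ of a $1$-cycle
is a symmetric tensor on $\R^2$, since each edge contributes a symmetric tensor.
Hence $\det(\gamma_1,n_1)+\det(\gamma_2,n_2)=0$, which forces $n_2=0$ and $n_1\in\Z(1,0)$.
Thus every $1$-cycle is homologous to a multiple of the horizontal circle, whose self-intersection is $0$.
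This circle is numerically trivial. Its homology class is nonzero, so it is not smash-nilpotent.
\end{ex}

\paragraph{2. Definitions and main theorems.}
An \emph{affine} map always has an integer linear part and an arbitrary real translation part.
A \emph{Bergman cone} is the support of the Bergman fan of a loopless matroid, up to an isomorphism of lattices.
Products of Bergman cones are Bergman cones, and so are the supports of the star fans of a rational fan on a Bergman cone
(see \cite{AP1}). Put $\T=[-\infty,\infty)$.

\begin{df}[tropical manifold]
A tropical manifold of dimension $n$ is a Hausdorff space $X$ with charts onto open subsets of products $B\times\T^s$,
where $B$ is a Bergman cone of dimension $n-s$. We require the following.

(1) Every point is the \emph{centre} $(0,-\infty,\dots,-\infty)$ of some chart.

(2) Near a given point let $y$ denote the coordinates that equal $-\infty$ at this point, and $z$ the remaining ones.
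Up to renumbering, the transition maps have the form $(z,y)\mapsto(g(z),y+h(z))$ with $g,h$ affine.

(3) The points with an infinite coordinate form a finite union of closed sets $D_i$.
Near the centre of a chart the sets $D_i$ through the centre are the $s$ hyperplanes $\{y_a=-\infty\}$, each taken once.
\end{df}

Below $X$ is compact and connected.
A \emph{stratum} consists of the points lying on a given collection of the $D_i$ and on no others.
The open stratum is denoted by $X^\circ$.
A real function is called \emph{affine} (respectively a \emph{PL-function})
if near each point it is an affine (respectively continuous piecewise affine) function of $z$ alone.

\begin{df}[polarized manifold]
We call $X$ \emph{polarized} in the following two cases.

(1) $X=N_\R/\Gamma$ is an \emph{abelian variety}:
there is a positive definite symmetric form $Q$ on $N_\R$ with $Q(\Gamma,N)\subset\Z$.

(2) $X$ is \emph{projective} \cite{AP1}:
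$X^\circ$ is the support of a polyhedral complex $Y\subset N_\R$ with rational slopes,
the recession cones of $Y$ form a unimodular fan with a strictly convex conewise integer linear function,
and $X$ is the closure of $Y$ in the tropical toric variety of this fan.
The vertices of $Y$ may be irrational.
\end{df}

A \emph{cell} is a relatively open convex polyhedron with rational slopes in a stratum of a chart,
with compact closure in that chart. Its tangent lattice is denoted by $N_\sigma$.
A \emph{partition} of $X$ (or of $X^\circ$) is a finite decomposition into cells in which the closure of each cell is a union of cells.
Subdividing in decreasing order of dimension, one finds a partition compatible with any finite set of cells.
We refine partitions without mention.

Write $\tau<\sigma$ if $\tau\subset\bar\sigma$ and $\dim\tau=\dim\sigma-1$.
Define the \emph{outer vector} $u_{\sigma,\tau}\in N_\sigma$ as follows.
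If the two cells lie in one stratum, it represents the generator of $N_\sigma/N_\tau$ pointing out of $\sigma$.
Otherwise the coordinate projection $\pi$ to the stratum of $\tau$ has a kernel of rank one on $N_\sigma$,
and $u_{\sigma,\tau}$ is its generator pointing towards $\tau$.
In that case put $i_{\sigma,\tau}=[N_\tau:\pi N_\sigma]$.

\begin{df}[Chow group, see \cite{MR,Co}]
A \emph{$p$-weight} $w$ is an integer function on the $p$-cells of a partition, considered up to refinement.
It is \emph{balanced} at a $(p-1)$-cell $\tau$ if $\sum w(\sigma)u_{\sigma,\tau}\in N_\tau$,
the sum being over the cells $\sigma>\tau$ in the stratum of $\tau$.
A \emph{tropical $p$-cycle} is a $p$-weight balanced everywhere.

Let $\PP^1=[-\infty,+\infty]$ have the coordinate $t$.
Let $W$ be a tropical $(p+1)$-cycle in $X\times\PP^1$ whose cells lie in $X\times\R$.
Its fibres $W_\pm$ are the weights on $X=X\times\{\pm\infty\}$ given by
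\[
W_\pm(\tau)=\sum_{\sigma>\tau}W(\sigma)\,|dt(u_{\sigma,\tau})|\,i_{\sigma,\tau}.
\]
The group $\CH_p(X)$ is the quotient of the group of tropical $p$-cycles by all differences $W_+-W_-$.
\end{df}

We now describe the coefficients.
Grade the algebra $E(N)=\La(N\oplus\R)$ by $\deg N=1$, $\deg\R=-1$, so that
$E_p(N)=\bigoplus_j\La^{p+j}N\otimes\La^j\R$.
An affine map $g(x)=Lx+a$ induces the map $g_*\alpha=e^a\wedge L\alpha$, and this is compatible with composition.
An affine function $f(x)=\ell(x)+c$ acts on $E(N)$ by
$f\cdot\alpha=\langle c\rangle\wedge\alpha+\iota_\ell\alpha$, where $\iota_\ell$ is the contraction.
This operator has degree $-1$ and square zero, so $E(N)$ is a module over $\La\Aff(N_\R)$.
Since $\iota_\ell e^x=\langle\ell(x)\rangle\wedge e^x$, we have
\begin{equation}\label{action}
f\cdot(e^x\wedge\alpha)=e^x\wedge\big(\langle f(x)\rangle\wedge\alpha+\iota_\ell\alpha\big),
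\qquad f\cdot g_*\alpha=g_*\big((f\circ g)\cdot\alpha\big).
\end{equation}
Let $\sigma$ be an oriented $q$-cell, $x\in\sigma$, and let $v_\sigma$ be the positive generator of $\La^qN_\sigma$. Put
\[
E(\sigma)=e^x\wedge E(N_\sigma),\qquad \nu_\sigma=e^x\wedge v_\sigma .
\]
Neither depends on $x$.
By (\ref{action}), $E(\sigma)$ is a free $\La\Aff(\sigma)$-module with the generator $\nu_\sigma$. Thus
\begin{equation}\label{free}
E_p(\sigma)=\La^{q-p}\Aff(\sigma)\cdot\nu_\sigma .
\end{equation}

\begin{df}[chains]
Put $\E(\tau)=\sum E(\sigma)$ and $\F(\tau)=\sum\La N_\sigma$,
where $\sigma$ runs over the cells in the stratum of $\tau$ with $\tau\subset\bar\sigma$.
The maps $g_*$ identify the groups $\E(\tau)$ in different charts.
For $\tau<\sigma$ there is a map $\E(\sigma)\to\E(\tau)$, which is an inclusion or $\pi_*$.
A \emph{$q$-chain} is a sum $\sum\sigma\otimes\alpha_\sigma$ over oriented $q$-cells, with $\alpha_\sigma\in\E_p(\sigma)$.
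The cellular boundary $\partial$ defines the groups $H_q(X,\E_p)$.
A chain is \emph{tangent} if $\alpha_\sigma\in E(\sigma)$ for all $\sigma$.
\end{df}

Each cell is an open ball on which the coefficients are constant.
The filtration by skeletons therefore shows that refinement does not change the homology.
The groups $H_q(X,\F_p)$ are the usual tropical homology.
Chains are pushed forward in the usual way.
The cross product of chains is $(\sigma\otimes\alpha)\times(\sigma'\otimes\alpha')=(\sigma\times\sigma')\otimes(\alpha\wedge\alpha')$,
where $\alpha\wedge\alpha'\in E(N\oplus N')$.

Let $F^j\E=\La^j\R\wedge\E$ and $F^j\K=\La^j\R\wedge\K$.
For $x\in\tau$ we have $\E(\tau)=e^x\wedge(\F(\tau)\otimes\La\R)$, and $\K_x=\Omega_x\otimes\La\R$. Hence
\begin{equation}\label{gr}
F^j\E_p/F^{j+1}\E_p=\F_{p+j}\otimes\La^j\R,\qquad F^j\K^k/F^{j+1}\K^k=\Omega^{k-j}\otimes\La^j\R .
\end{equation}

\begin{lm}\label{bal}
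Let $c=\sum\sigma\otimes\omega_\sigma\cdot\nu_\sigma$ be a tangent $q$-chain in one stratum, with $\omega_\sigma\in\La^m\Aff(\sigma)$.
Let $\tau$ be a $(q-1)$-cell of this stratum.
The coefficient of $\partial c$ at $\tau$ lies in $E(\tau)$ if and only if
\[
\sum_{\sigma>\tau}u_{\sigma,\tau}\otimes\omega_\sigma|_\tau=0\quad\text{in}\quad(N/N_\tau)\otimes\La^m\Aff(\tau).
\]
\end{lm}
\begin{proof}
Orient $\sigma$ so that $\nu_\sigma=u\wedge\nu_\tau$, where $u=u_{\sigma,\tau}$.
From $f\cdot(u\wedge\alpha)=df(u)\alpha-u\wedge(f\cdot\alpha)$ we get
$\omega_\sigma\cdot\nu_\sigma\equiv(-1)^mu\wedge(\omega_\sigma|_\tau\cdot\nu_\tau)$ modulo $E(\tau)$.
The multiplication $(N/N_\tau)\otimes E(\tau)\to E(N)/E(\tau)$ is injective. Now use (\ref{free}).
\end{proof}

To a $p$-weight $Z$ assign the chain $[Z]=\sum Z(\sigma)\,\sigma\otimes\nu_\sigma$ with coefficients in $\E_p$.
A cell $\sigma$ contributes no boundary in other strata, because $\pi u_{\sigma,\tau}=0$.
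By Lemma \ref{bal} with $m=0$, the weight $Z$ is a tropical cycle exactly when $\partial[Z]=0$.
Clearly $[Z\times Z']=[Z]\times[Z']$.

\begin{thm}\label{thm1}
The map $Z\mapsto[Z]$ induces an isomorphism $\CH_p(X)\to H_p(X,\E_p)$.
\end{thm}

\begin{df}[admissible chains]
A chain is \emph{transversal} if its germ at each point, in a chart $B\times\T^s$ centred there,
has the form $c'\times[\T^s]$ with $c'$ a chain on $B$.
A weight $w$ is transversal if $[w]$ is.
A chain $c$ is \emph{admissible} if it is transversal and both $c$ and $\partial c$ are tangent.
\end{df}

We shall see that every class in $\CH_p(X)$ contains a transversal cycle,
and that $H_q(X,\E_p)=H^{n-q}(X,\K^{n-p})$.
Cycles in $X^\circ$ have an intersection product \cite{Sh,FR}.
It is local, bilinear and commutative, has the unit $X^\circ$, and is compatible with cartesian products.
It satisfies $(f\cdot W)\cdot W'=f\cdot(W\cdot W')$, where $f\cdot W$ is the divisor of a PL-function $f$ on $W$ \cite{AR}.
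In particular a product of transversal cycles is transversal.

\begin{thm}\label{thm2}
The intersection of transversal cycles makes $\CH^*(X)$ a ring.
The isomorphisms $\CH^k(X)\to H^k(X,\K^k)$, taken with suitable signs depending only on $k$ and $n$,
carry this product to the product of cocycles.
\end{thm}

Let $F^j\CH^k(X)$ be the image of $H^k(X,F^j\K^k)=H_{n-k}(X,F^j\E_{n-k})$.
Put $H^{a,q}=H^q(X,\Omega^a)\otimes\Q$.
A \emph{correspondence} $\xi\in\CH^*(X\times X')$ acts by $Z\mapsto{\rm pr}_{X'*}(\xi\cdot(Z\times X'))$.
It acts on tropical cohomology by the same formula.

\begin{thm}[Bloch--Beilinson filtration]\label{thm3}\

{\rm(1)} $F^1\CH^k(X)$ is the kernel of the map $\CH^k(X)\to H^k(X,\Omega^k)$, and $F^{k+1}\CH^k(X)=0$.

{\rm(2)} $F^i\cdot F^j\subset F^{i+j}$, and correspondences preserve the filtration.

{\rm(3)} If $j\geq1$ and a correspondence vanishes on $H^{k-j,k}$, then it maps $F^j\CH^k(X)$ into $F^{j+1}\CH^*(X')$.
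\end{thm}

\begin{thm}[nilpotence]\label{thm4}
Let $Z$ be a tropical cycle of codimension $k$ in $X$.

{\rm(1)} If the class of $Z$ in $H^k(X,\Omega^k)$ is zero, then $Z^{\times m}=0$ in $\CH^*(X^m)$ for all large $m$.

{\rm(2)} $Z$ is smash-nilpotent if and only if its class in $H^{k,k}$ is zero.

{\rm(3)} Let $X$ be polarized. Then $Z$ is smash-nilpotent if and only if it is numerically trivial,
that is, $\deg(Z\cdot Z')=0$ for all $Z'\in\CH^{n-k}(X)$.
\end{thm}

Let $\varphi\colon H^{a,q}\to H^{a-1,q+1}\otimes\R$ be the connecting map of the sequence
$0\to\Omega^{a-1}\otimes\R\to\K^a/F^2\K^a\to\Omega^a\to0$.
It plays the role of the eigenwave of \cite{MZ2}. Extend it linearly over $\La\R$.
The long exact sequences give the \emph{Abel--Jacobi map}
\[
F^1\CH^k(X)\longrightarrow (H^{k-1,k}\otimes\R)\big/\varphi H^{k-1}(X,\Omega^k),
\]
whose kernel is $F^2\CH^k(X)$.
For $k=n$ it is, up to sign, the Albanese map,
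since in a chart $e^x-e^{x'}$ equals $x-x'\in N\otimes\R$ modulo $F^2$.

\begin{thm}\label{thm5}
Let $X$ be polarized.

{\rm(1)} The space $(F^j\CH^k(X)/F^{j+1}\CH^k(X))\otimes\Q$ is the middle homology of the complex
\begin{equation}\label{koszul}
H^{k-j+1,k-1}\otimes\La^{j-1}\R\xrightarrow{\varphi}H^{k-j,k}\otimes\La^j\R\xrightarrow{\varphi}H^{k-j-1,k+1}\otimes\La^{j+1}\R .
\end{equation}

{\rm(2)} The group $F^2\CH^k(X)$ is a $\Q$-vector space.
In particular the Abel--Jacobi map is injective on torsion in every codimension.
\end{thm}

For $k=n$, part (2) is the tropical Roitman theorem.
The case $j=0$ of part (1) concerns the image of the cycle class map (compare \cite{AP2}).
We use it only as a step towards Theorem \ref{thm4}(3).
The next three statements need no polarization.
They are the analogues of Mumford's theorem with Bloch's conjectural converse,
of the Bloch--Beilinson conjecture over number fields, and of Beauville's conjectures \cite{Be}.

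\begin{cor}\label{cor1}
For $j\geq1$ the group $F^j\CH_0(X)/F^{j+1}\CH_0(X)$ vanishes if and only if $H^{j,0}=0$.
So the Albanese map is injective exactly when $X$ has no nonzero global tropical forms of degree $\geq2$.
\end{cor}

\begin{cor}\label{cor2}
Suppose that the transition maps of $X$, and the cells of a partition carrying the cycle $Z$, are defined over $\Q$.
If $Z\in F^2\CH^k(X)$, then $Z$ is rationally trivial.
\end{cor}

\begin{cor}\label{cor3}
If $X$ is a torus, then $\CH_p(X)\otimes\Q$ is the direct sum, over $0\leq j\leq n-p$,
of the subspaces on which the push-forward under $x\mapsto mx$ equals $m^{2p+j}$ for all $m\geq1$.
The summand with $j=0$ injects into tropical homology.
\end{cor}

\paragraph{3. Tangent chains on a fan.}
Let $\Sigma$ be a unimodular fan whose support is a Bergman cone of dimension $d$.
For a ray $\rho$ let $e_\rho$ be its primitive vector,
and let $\chi_\rho$ be the conewise linear function equal to $1$ at $e_\rho$ and to $0$ on the other rays.
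We identify a cone $\eta$ with its set of rays and write $e_\eta$, $\chi_\eta$ for the exterior products over $\rho\in\eta$.
The star fan of $\eta$ in $(N/N_\eta)_\R$ is denoted by $\Sigma^\eta$.

Fix $p$ and consider the complex $C(\Sigma)$ with terms $C_q=\bigoplus_{\dim\sigma=q}\F_p(\sigma)$.
We use two known forms of Poincar\'e duality over $\Z$.

(A) \cite[\S 5]{JRS}. The homology of $C(\Sigma)$ vanishes in degrees $q\neq d$.
Every $d$-cycle is the contraction of the fundamental chain $\sum\sigma\otimes v_\sigma$ with an element of $\La^{d-p}N^*$.

(B) \cite{GS}. Every balanced weight on $\Sigma$ is an integer combination of cycles $f_1\cdots f_r\cdot\Sigma$
with conewise integer linear functions $f_i$.

Let $I(\Sigma)\subset C(\Sigma)$ consist of the chains $c$ such that
the coefficients of $c$ and of $\partial c$ at every cone $\sigma$ lie in $\La^pN_\sigma$.

\begin{utt}\label{fan}
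The inclusion $I(\Sigma)\subset C(\Sigma)$ is a quasi-isomorphism.
The group $I_{p+m}(\Sigma)$ is spanned by the chains $\sum_{\sigma\supset\eta}w(\sigma)\,\sigma\otimes\chi_\eta\cdot v_\sigma$,
where $\dim\eta=m$ and $w$ is a balanced $p$-weight on $\Sigma^\eta$.
\end{utt}
\begin{proof}
Write $\F_b(\Sigma^\sigma)$ for the coefficient group at the vertex of $\Sigma^\sigma$.
A complement to $N_\sigma$ in $N$ gives $\F_p(\sigma)=\bigoplus_b\La^{p-b}N_\sigma\otimes\F_b(\Sigma^\sigma)$.
The sum $P_b(\sigma)$ of the terms with index $\leq b$ does not depend on the complement,
and $P_b(\sigma)\subset P_{b+1}(\tau)$ for $\tau<\sigma$.
Hence the groups $\bigoplus_{\dim\sigma=q}P_{m+p-q}(\sigma)$ form a subcomplex $G_m=G_m(\Sigma)$.
We have $G_{-1}=0$, and $G_0$ lives in degrees $q\leq p$.

In degree $q$ the quotient $G_m/G_{m-1}$ is the sum of the groups
$e_{\sigma\setminus\eta}\otimes\F_{m+p-q}(\Sigma^\sigma)$ over the pairs $\eta\subset\sigma$ of dimensions $m,q$.
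Consider the component of the differential from $\sigma$ to $\tau=\sigma\setminus\rho$.
It is zero if $\rho\in\eta$, because then $e_{\sigma\setminus\eta}$ is tangent to $\tau$.
If $\rho\notin\eta$, it sends $e_{\sigma\setminus\eta}\otimes\alpha$ to $\pm e_{\tau\setminus\eta}\otimes(e_\rho\wedge\alpha)$.
Orienting $\sigma$ by $e_\eta\wedge e_{\sigma\setminus\eta}$, we obtain
\begin{equation}\label{split}
G_m/G_{m-1}\cong\bigoplus_{\dim\eta=m}G_0(\Sigma^\eta),\quad\text{with degrees raised by }m.
\end{equation}

We show by induction on $d$ that $G_0(\Sigma)$ has homology only in degree $p$.
If $p>d$, the complex is zero. Let $p\leq d$.
By (\ref{split}) and induction, $H_q(C/G_0)=0$ for $q\leq p$.
So for $q<p$ the group $H_q(G_0)$ injects into $H_q(C)$, which vanishes by (A).

Thus for every $m\geq0$ the complex $G_m/G_{m-1}$ has homology only in its top degree $p+m$.
That homology is the group of chains in $P_0$ with boundary in $P_0$, which is $I_{p+m}$.
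If $I(\Sigma)$ is filtered by the subcomplexes $I_{\leq p+m}$,
the inclusion is therefore a quasi-isomorphism on each graded piece. This proves the first statement.
The second follows from (\ref{split}),
since $H_p(G_0(\Sigma^\eta))$ is the group of balanced $p$-weights
and $\chi_\eta\cdot(e_\eta\wedge e_{\sigma\setminus\eta})=\pm e_{\sigma\setminus\eta}$ with a sign depending only on $m$.
\end{proof}

Return to $X$ and fix $p$.
Let $\C_q$ be the sheaf of germs of $q$-chains with coefficients in $\E_p$,
and let $\I_q$ be the subsheaf of admissible chains.
By (\ref{free}), $\I_q=0$ for $q<p$, and $\I_p$ is the sheaf of transversal tropical cycles.
The sheaves $\C_q$ are soft:
a chain given near a closed set can be restricted to a smaller polyhedral neighbourhood and extended by zero.

For a transversal $(p+m)$-weight $w$ and an exterior product $\omega=f_1\wedge\dots\wedge f_m$ of PL-functions, define the \emph{symbol}
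\[
\{w;\omega\}=\sum w(\sigma)\,\sigma\otimes\omega|_\sigma\cdot\nu_\sigma .
\]
It is a transversal tangent chain.

\begin{cor}\label{local}
{\rm(1)} The inclusion $\I\subset\C$ is a quasi-isomorphism of complexes of sheaves.

{\rm(2)} The map $\omega\mapsto\{X;\omega\}$ makes $\C_n\to\C_{n-1}\to\cdots$ a resolution of $\K^{n-p}$.
The same holds for the parts $F^j$. Hence $H_q(X,F^j\E_p)=H^{n-q}(X,F^j\K^{n-p})$.

{\rm(3)} The stalks of $\I$ are spanned by the symbols $\{W;\omega\}$ in which $W$ is a germ of a transversal tropical cycle.
\end{cor}
\begin{proof}
Take a chart $B\times\T^s$ centred at $x$.
A cell adjacent to $x$ meets a small box around $x$ in a convex set.
So refinement does not change the homology of germs at $x$, and we may use a product partition.
Its complex is the tensor product of the complex of $B$
and $s$ copies of the complex $\La(\Z e)\to\Z$, $1\mapsto1$, $e\mapsto0$.
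Thus $c'\mapsto c'\times[\T^s]$ is a quasi-isomorphism, and we may assume $s=0$.

All cones of $B$ contain the origin in their closure.
Therefore $\C_x$ and $\I_x$ are the direct limits, over unimodular fans $\Sigma$ on $B$,
of $\bigoplus_jC(\Sigma)\otimes\La^j\R$ and $\bigoplus_jI(\Sigma)\otimes\La^j\R$,
where the $j$-th term is taken with $p+j$ in place of $p$.
The groups $\La^j\R$ are flat, so (1) and (2) follow from Proposition \ref{fan} and (A).

For (3), take a weight $w$ on $\Sigma^\eta$ as in Proposition \ref{fan} and write it in the form (B).
Extend the functions to piecewise linear functions on $(N/N_\eta)_\R$ and pull them back to $B$.
The same expression then gives a cycle $W$ in $B$ that coincides with $w$ on the open star of $\eta$.
Outside this star one of the factors of $\chi_\eta$ vanishes.
So the chain of Proposition \ref{fan} equals $\{W;\chi_\eta\}$.
The factors from $\La^j\R$ are supplied by constant functions.
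\end{proof}

\paragraph{4. Proof of Theorem \ref{thm1}.}
For a closed set $S$ in an open set $U$ there is a PL-function $\psi\geq0$, positive on $S$, with support in $U$.
Indeed, one can take a finite sum of functions
$\max(0,\min(\varepsilon-|z|_\infty,-y_1-1/\varepsilon,\dots,-y_s-1/\varepsilon))$ in centred charts.
The formula $\max(-A\psi,\min(f,A\psi))$, with a large integer $A$, shows that the sheaf of PL-functions is soft.

The main step is to prove the same for $\I_q$, $q>p$.
Cutting off the functions in a symbol does not respect the relations between symbols.
We overcome this by writing a chain in a global normal form.

\begin{lm}\label{coord}
Let PL-functions $f_1,\dots,f_l$ on $X$ and a partition of $X^\circ$ be given.
There are a refinement and finitely many PL-functions $x_\rho\geq0$ such that

{\rm(1)} each $f_i$ is an integer combination of the $x_\rho$;

{\rm(2)} on each cell every $x_\rho$ is affine and is either positive or identically zero,
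and the positive ones are linearly independent over $\Z$.
\end{lm}
\begin{proof}
We may assume that $f=(f_1,\dots,f_l)$ is affine on the cells.
The sets $f(\sigma)\subset\R^l$ are defined by the signs of finitely many affine functions.
Let $\gamma_1,\dots,\gamma_r$ be a basis of the subgroup of $\R$ generated by their constant terms,
and put $\gamma=(\gamma_1,\dots,\gamma_r)$.
Identify $\R^l$ with $\R^l\times\{\gamma\}\subset\R^{l+r}$.
Our affine functions become restrictions of integer linear forms.
Choose a complete unimodular fan in $\R^{l+r}$ such that these forms have constant signs on its relatively open cones.
Put $x_\rho=\chi_\rho\circ f$ for the rays $\rho$ of this fan. Property (1) is clear.

The new cells are the nonempty sets $\sigma'=\sigma\cap f^{-1}(\theta)$, where $\theta$ is a relatively open cone.
By the choice of the fan, $f(\sigma')$ is the whole set $\theta\cap(\R^l\times\{\gamma\})$.
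The function $x_\rho$ is positive on $\sigma'$ if $\rho$ is a ray of $\theta$, and is zero otherwise.
An integer relation between the positive functions gives a rational linear form $\ell$
on the linear span $H$ of $\theta$ that vanishes on $H\cap(\R^l\times\{\gamma\})$.
Then $\ell$ vanishes on $H\cap(\R^l\times\{0\})$, so it is the pull-back of a rational form $\mu$ on $\R^r$, and $\mu(\gamma)=0$.
The $\gamma_i$ are independent over $\Q$. Hence $\mu=0$ and the relation is trivial.
\end{proof}

For a set $\eta$ of indices let $x_\eta$ be the exterior product of the $x_\rho$, $\rho\in\eta$, in a fixed order.
Let $O_\eta$ be the open set on which all these functions are positive.

\begin{lm}\label{normal}
Let $c$ be a transversal tangent $(p+m)$-chain on $X$.
There are functions $x_\rho$ as in Lemma \ref{coord} and transversal weights $w_\eta$ such that
$c=\sum_{|\eta|=m}\{w_\eta;x_\eta\}$.
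The weight $w_\eta$ is balanced at every $(p+m-1)$-cell $\tau\subset O_\eta\cap X^\circ$ at which $\partial c$ is tangent.
\end{lm}
\begin{proof}
Write $c=\sum\sigma\otimes\omega_\sigma\cdot\nu_\sigma$.
By transversality, near any point the $\omega_\sigma$ are sums of products of germs of affine functions on $X$.
These germs extend to PL-functions, and $X$ is compact.
So after a refinement all $\omega_\sigma$ are expressed through finitely many PL-functions $f_i$ on $X$.
Apply Lemma \ref{coord}.
On a cell $\sigma$ the products $x_\eta|_\sigma$ with $\sigma\subset O_\eta$ are linearly independent.
Hence there is a unique expansion $\omega_\sigma=\sum w_\eta(\sigma)\,x_\eta|_\sigma$
in which $w_\eta(\sigma)=0$ unless $\sigma\subset O_\eta$.
Near a boundary point neither $c$ nor the $x_\rho$ depend on $y$, so by uniqueness $w_\eta$ is transversal.
The condition of Lemma \ref{bal} at $\tau$ reads
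\[
\sum_{\eta\colon\tau\subset O_\eta}\Big(\sum_{\sigma>\tau}w_\eta(\sigma)u_{\sigma,\tau}\Big)\otimes x_\eta|_\tau=0 .
\]
These $x_\eta|_\tau$ are independent too, so each inner sum vanishes in $N/N_\tau$.
\end{proof}

Conversely, Lemma \ref{bal} shows that a symbol $\{w;f_1\wedge\dots\wedge f_m\}$ is admissible under the following condition.

($*$) At each $(p+m-1)$-cell of $X^\circ$, either $w$ is balanced or one of the $f_i$ vanishes identically.

\begin{lm}\label{soft}
The sheaf $\I_q$ is soft for $q>p$.
\end{lm}
\begin{proof}
Let an admissible chain be given on a neighbourhood $U$ of a closed set $S$, and take $\psi$ as above.
Let $c$ be the part of the chain in $\{\psi>0\}$, extended by zero.
It is transversal and tangent, and $\partial c$ is tangent on $\{\psi>0\}$.
Write $c$ as in Lemma \ref{normal}.
Each $\eta$ is nonempty because $q>p$.
In each product $x_\eta$ replace one factor $x_\rho$ by $\min(x_\rho,A\psi)$, where $A$ is a large integer.
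Nothing changes near $S$, and the new symbols satisfy ($*$) everywhere.
Their sum is the required extension.
\end{proof}

\begin{lm}\label{rat}
{\rm(1)} If $Z$ is rationally trivial, then $[Z]$ is a boundary.

{\rm(2)} If $[Z]$ is the boundary of an admissible chain, then $Z$ is rationally trivial.
\end{lm}
\begin{proof}
(1) Let $Z=W_+-W_-$. Apply the affine function $t$ to the coefficients of $[W]$.
By (\ref{action}) the resulting chain $t\cdot[W]$ has no boundary in $X\times\R$.
Let $\tau<\sigma$ lie in $X\times\{\pm\infty\}$, and write $\nu_\sigma=u\wedge\alpha$ with $u=u_{\sigma,\tau}$.
Since $\pi u=0$, we get $\pi_*(t\cdot\nu_\sigma)=dt(u)\,\pi_*\alpha=dt(u)\,i_{\sigma,\tau}\,\nu_\tau$.
So the projection of $t\cdot[W]$ to $X$ has the boundary $[W_+]-[W_-]$.

(2) By Lemma \ref{normal} we may assume that $[Z]=\partial\{w;f\}$, where the symbol satisfies ($*$).
For a $p$-cell $\tau\subset X^\circ$ choose an affine function $g$ equal to $f$ on $\tau$, taking $g=0$ if $f|_\tau=0$.
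The chain $g\cdot[w]$ has no boundary at $\tau$, and $(f-g)\cdot\nu_\sigma=d(f-g)(u_{\sigma,\tau})\,\nu_\tau$. Hence
\begin{equation}\label{div}
Z(\tau)=\sum_{\sigma>\tau}w(\sigma)\,d(f|_\sigma-g)(u_{\sigma,\tau}).
\end{equation}
In $X^\circ\times\R$ take the graph of $f$ over $w$, minus the graph of $0$ over $w$.
By ($*$) and (\ref{div}), this weight can fail to be balanced only at the graphs of the functions $f|_\tau$,
where the sum of its outer vectors is $Z(\tau)\cdot(0,1)$.
Add the cells $\{(x,t)\colon x\in\tau,\ t>f(x)\}$ with weights $Z(\tau)$.
They remove this defect, and they are balanced along their vertical faces because $Z$ is a cycle.
We obtain a tropical cycle $W$. As $f$ is bounded, $W_+=Z$ and $W_-=0$.
\end{proof}

The next lemma is needed only if $X\neq X^\circ$.

\begin{lm}\label{move}
Every tropical cycle is rationally equivalent to a transversal one.
\end{lm}
\begin{proof}
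Fix $D=D_i$. Near $D$ we have local coordinates $(b,y)$, where $b\in D$ and $D=\{y=-\infty\}$.
The different coordinates $y$ differ by affine functions of $b$.
Since the sheaf of PL-functions is soft, there are local PL-functions $s(b)$
such that the differences $y-s(b)$ glue to one function near $D$.
After subtracting a large constant from $s$, the sets $\{y<s(b)+1\}$ glue to a collar of $D$.

It suffices to treat a $p$-cycle $Z$ lying in one stratum.
On the part of $Z\times\R$ over the collar consider the finite piecewise affine function
\[
g(b,y,t)=\max\big(y,\ s(b)+\min(t,0)\big).
\]
Take its graph $y'=g$, and complete it to a cycle by the downward vertical cells over the divisor of $g$ \cite{AR}.
Push this cycle forward under $(b,y,y',t)\mapsto(b,y',t)$.
The result does not depend on the chart, and it equals $Z\times\R$ where $y'>s(b)$.
So it extends by $Z\times\R$ to a cycle $W$ in $X\times\PP^1$.

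We claim that $W_-=Z$.
A point $(b,y',t)$ of $W$ with $t<0$ comes from a point $(b,y)$ of $Z$
such that either $y'=y$, or both $y$ and $y'$ are at most $s(b)+t$.
Thus $W_-$ is supported on the closure of $Z$, and it is enough to compare the weights at a general point of $Z$.
If $Z$ is not in $D$, then near such a point $W=Z\times\R$ for $t\ll0$.
If $Z$ is in $D$, then there $W$ is the graph of the affine function $y'=s(b)+t$.
In both cases the weights agree.

For $t>0$ we have $W=W_+\times\R$.
In the region $y'<s(b)$ only the vertical cells contribute to $W_+$.
So $W_+$ has no cells in $D$, and near $D$ it is a cylinder in the direction $y$.
If $Z$ already had this property for another $D_{i'}$, then $W_+$ keeps it.
Indeed, near the compact segments $\{b\}\times[-\infty,s(b)]$ with $b\in D_{i'}$,
neither $Z$ nor $s$ depends on the coordinate defining $D_{i'}$.
Applying the construction to all $D_i$ in turn, we get a transversal cycle.
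\end{proof}

We finish the proof of Theorem \ref{thm1}.
Let ${\mathcal M}_q=\I_{q-1}\oplus\C_q$ be the mapping cone of $\I\subset\C$,
and let ${\mathcal Z}_q\subset{\mathcal M}_q$ be the kernel of its differential.
By Corollary \ref{local} the sequences $0\to{\mathcal Z}_q\to{\mathcal M}_q\to{\mathcal Z}_{q-1}\to0$ are exact,
and ${\mathcal Z}_q=0$ for $q>n$.
By Lemma \ref{soft}, ${\mathcal M}_q$ is soft for $q\geq p+2$.
A quotient of soft sheaves is soft, so descending induction shows that ${\mathcal Z}_q$ is soft for $q\geq p+1$.
Hence ${\mathcal M}_q(X)\to{\mathcal Z}_{q-1}(X)$ is onto for $q\geq p+1$.
Thus ${\mathcal M}(X)$ has no homology in degrees $p$ and $p+1$, and the map
\[
\I_p(X)/\partial\I_{p+1}(X)\longrightarrow H_p(X,\E_p)
\]
is an isomorphism.
By Lemma \ref{rat} it factors through $\CH_p(X)$, and by Lemma \ref{move} the first factor is surjective.
So both factors are isomorphisms.\qed

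\paragraph{5. Proof of Theorem \ref{thm2}.}
Let $W$ be a germ of a transversal cycle.
On $(p+m)$-chains with coefficients in $\E_p$ put $\delta=(-1)^m\partial$. Then
\begin{equation}\label{leib}
\delta\{W;f_1\wedge\dots\wedge f_m\}=\sum_i(-1)^{i-1}\{f_i\cdot W;\ f_1\wedge\dots\widehat{f_i}\dots\wedge f_m\}.
\end{equation}
To check this at a cell $\tau$, write $f_i=g_i+h_i$ with $g_i$ affine and $h_i|_\tau=0$.
The term containing only the $g_i$ has no boundary at $\tau$.
On a cell $\sigma>\tau$ the affine functions vanishing on $\tau$ form a cyclic group, so $h_i\wedge h_j=0$ there.
In the remaining terms move $h_i$ to the last place, with the sign $(-1)^{m-i}$.
Finally, $\sum_\sigma W(\sigma)\,h_i\cdot\nu_\sigma=-(f_i\cdot W)(\tau)\,\nu_\tau$,
because the divisor is defined by the slopes along the inner vectors.

Now take the sheaves $\I$ for all $p$ together, and define on their stalks
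\[
\{W;\omega\}\,\{W';\omega'\}=\{W\cdot W';\ \omega\wedge\omega'\}.
\]
By Corollary \ref{local}(3) such symbols span the stalks. We check that the product is well defined.
Suppose that $\sum_a\{W_a;\omega_a\}=0$ near a point.
Extend the functions to $X$ and apply Lemma \ref{coord} to a partition carrying all the $W_a$.
Write $\omega_a=\sum_\eta n_{a\eta}x_\eta$ with $n_{a\eta}\in\Z$, and put $W_\eta=\sum_an_{a\eta}W_a$.
By linear independence $W_\eta$ vanishes on the open set $O_\eta$.
By locality so does $W_\eta\cdot W'$.
Therefore $\sum_a\{W_a\cdot W';\omega_a\wedge\omega'\}=\sum_\eta\{W_\eta\cdot W';x_\eta\wedge\omega'\}=0$.
The second factor is treated in the same way.

Let $\I^{k,j}$ be the sheaf $\I_{n-j}$ with coefficients in $\E_{n-k}$.
By Corollary \ref{local}, $(\I^{k,*},\delta)$ is a resolution of $\K^k$.
By (\ref{leib}), $\delta(ab)=(\delta a)b+(-1)^{k-j}a\,\delta b$ for $a\in\I^{k,j}$, $b\in\I^{k',j'}$.
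Hence $a\otimes b\mapsto(-1)^{kj'}ab$ is a map of complexes extending the product $\K^k\otimes\K^{k'}\to\K^{k+k'}$.
Such a pairing of resolutions is compatible with the cup product \cite[II.6.6]{Go}.
So the canonical maps $\kappa\colon\I^{k,k}(X)\to H^k(X,\K^k)$ satisfy
$\kappa(Z)\smallsmile\kappa(Z')=(-1)^{kk'}\kappa(Z\cdot Z')$,
and the maps $(-1)^{k(k-1)/2}\kappa$ are multiplicative.
Up to sign, $\kappa$ is the map of Theorem \ref{thm1} restricted to transversal cycles.
Both statements of the theorem follow.\qed

\paragraph{6. The ideal of constants.}
\begin{proof}[Proof of Theorem \ref{thm3}]
Part (1) follows from (\ref{gr}), and the inclusion $F^i\cdot F^j\subset F^{i+j}$ from Theorem \ref{thm2}.
The action of a correspondence $\xi$ is composed of a cross product, a cup product and a push-forward.
Each of them is defined on homology with coefficients in $F^j\E$, compatibly for all $j$.
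So $\xi$ preserves the filtration.
On homology with coefficients in $F^j\E/F^{j+1}\E$ each of them is, up to sign,
the corresponding operation of tropical homology tensored with the identity of $\La^j\R$.
Under the hypothesis of (3), $\xi$ therefore sends $H^k(X,F^j\K^k)$ to classes whose reduction modulo $F^{j+1}\K$ is zero.
These classes come from $F^{j+1}\K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}, parts {\rm(1)} and {\rm(2)}]
(1) The chain $[Z]$ is homologous to a cycle $c$ with coefficients in $F^1\E$.
There are finitely many coefficients.
So they all lie in the ideal generated by finitely many elements $\langle t_1\rangle,\dots,\langle t_r\rangle$.
In each term of $c^{\times m}$ with $m>r$ some $\langle t_i\rangle$ occurs twice.
Hence $c^{\times m}=0$ as a chain, and $[Z^{\times m}]=[Z]^{\times m}$ is a boundary.
Apply Theorem \ref{thm1} to $X^m$.

(2) If the class of $Z$ in $H^{k,k}$ vanishes, then (1) applies to a multiple $dZ$.
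So $d^{m_0}Z^{\times m}=0$ for some $m_0$ and all $m\geq m_0$, and $d^{m_0}$ divides $m!$ for large $m$.
If the class is nonzero, then by the K\"unneth formula over $\Q$ the class of every power $Z^{\times m}$ is nonzero.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1}--\ref{cor3}]
By (\ref{gr}), $F^j\CH_p/F^{j+1}\CH_p$ is a subquotient of $H_p(X,\F_{p+j})\otimes\La^j\R$.

The space $H_0(X,\F_j)\otimes\Q$ is dual to $H^{j,0}$, which gives one half of Corollary \ref{cor1}.
For the other half fix a partition and choose an origin in each cell.
The maps $\E(\sigma)\to\E(\tau)$ take the form $\alpha\mapsto e^a\wedge L\alpha$ with finitely many vectors $a$.
Let $R_0\subset\R$ be the $\Q$-span of their coordinates.
Modulo $R_0$ all these $e^a$ equal $1$.
We get a map of coefficient systems $\E_0\to\F_j\otimes\La^j(\R/R_0)$
which is surjective on $F^j\E_0$ and zero on $F^{j+1}\E_0$.
As $H_0$ is right exact, $F^j\CH_0/F^{j+1}\CH_0$ maps onto $H_0(X,\F_j)\otimes\La^j(\R/R_0)$.
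This group is nonzero if $H^{j,0}\neq0$.

In the situation of Corollary \ref{cor2}, a $\Q$-linear projection $\R\to\Q\subset\R$
induces an endomorphism of the chain complex of the given partition.
It fixes $[Z]$, and it kills $F^2\E$ because $\La^2\Q=0$. So $[Z]$ is a boundary.

For a torus, $H_p(X,\F_{p+j})=\La^p\Gamma\otimes\La^{p+j}N$, and $x\mapsto mx$ acts on this group as $m^{2p+j}$.
For $m=2$ these numbers are distinct, so over $\Q$ the eigenspaces split the filtration.
The maps with other $m$ commute with this one and preserve the splitting. This proves Corollary \ref{cor3}.
\end{proof}

\paragraph{7. Polarized manifolds.}
Let $A^k(X)\subset H^{k,k}$ be the $\Q$-span of the classes of tropical cycles.

\begin{lm}\label{kahler}
If $X$ is polarized, there is a class $h\in A^1(X)$ such that

{\rm(1)} $h^{n-a-q}\colon H^{a,q}\to H^{n-q,n-a}$ is an isomorphism for $a+q\leq n$;

{\rm(2)} for $2k\leq n$ the form $\deg(h^{n-2k}\alpha^2)$ is definite on $\{\alpha\in A^k(X)\colon h^{n-2k+1}\alpha=0\}$.
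\end{lm}
\begin{proof}
For an abelian variety let $h$ be the class of $Q$.
It lifts to $H^1(X,\K^1)$ by the cocycle $\gamma\mapsto Q(\gamma,x)+Q(\gamma,\gamma)/2$, so $h\in A^1(X)$.
In $Q$-orthonormal coordinates, $H^{a,q}\otimes\R$ is the real span of the forms $dz_I\wedge d\bar z_J$
on ${\mathbb C}^n$ with $|I|=a$, $|J|=q$.
The class $h$ is proportional to the K\"ahler form.
The homology class of a tropical cycle is a real combination of the tensors $v_\sigma\otimes v_\sigma$.
Hence the coefficients of $\alpha\in A^k(X)$ are symmetric in $I,J$, that is, $\bar\alpha=(-1)^k\alpha$.
Now (1) and (2) are the hard Lefschetz theorem and the Hodge--Riemann relations for constant forms.

For a projective manifold let $h$ be the class of the line bundle given by the strictly convex function.
Suppose first that the vertices of $Y$ are rational, so that $Y$ has a unimodular triangulation after rescaling \cite{AP1}.
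Then \cite[Theorem 1.4]{AP1} gives (1).
It also gives the definiteness of $\deg(h^{n-2k}\alpha^2)$
on the classes in $H^{k,k}$ killed by $h^{n-2k+1}$ and by the monodromy operator.
The monodromy operator kills the classes of cycles \cite{MZ2,AP2}, so (2) holds.

In general, the combinatorial type of $Y$ is determined by the signs of finitely many rational combinations
of the constant terms in its defining inequalities.
Choose a $\Q$-linear map $\lambda\colon\R\to\Q$ that preserves these signs, and apply it to the constant terms.
We get a complex with rational vertices and with the same faces, tangent lattices, local cones and recession cones.
Let $X^\lambda$ be its closure.
The closures of the faces, with their faces at infinity, make $X$ and $X^\lambda$ isomorphic regular cell complexes.
This identifies their tropical cohomology rings, the classes $h$ and the degree maps.
The endomorphism $\La({\rm id}\oplus\lambda)$ of $E(N)$ sends $e^v$, for a vertex $v$, to $e^{\lambda(v)}$.
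So it gives a map $H_p(X,\E_p)\to H_p(X^\lambda,\E_p)$ that lifts the identity of tropical homology.
By Theorem \ref{thm1}, $A^k(X)\subset A^k(X^\lambda)$. The lemma for $X$ follows from the lemma for $X^\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5}]
(1) We use Deligne's degeneration argument \cite{De}.
Take the direct sum over $k$ of the spectral sequences of the finitely filtered sheaves $\K^k\otimes\Q$,
and denote its pages by $S_r$.
The terms of $S_1$ are $H^{a,q}\otimes\La^j\R$, and $d_r$ changes $(a,q,j)$ to $(a-r,q+1,j+r)$.
Multiplication by constants acts on the spectral sequence, so $d_1=\pm\varphi$.
Let $S_r(w)$ be the sum of the terms with $a+q=w$. Then $d_r$ maps $S_r(w)$ to $S_r(w-r+1)$.

The cup product with a lift of $h$ to $H^1(X,\K^1)\otimes\Q$ is an operator $L$ on the spectral sequence.
By Lemma \ref{kahler}(1), $L^i\colon S_1(n-i)\to S_1(n+i)$ is an isomorphism.
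Since $d_1$ preserves $w$, the same holds on $S_2$.
Let $r\geq2$ and suppose that $S_r=S_2$.
If $\alpha\in S_r(n-i)$ and $L^{i+1}\alpha=0$, then $L^{i+r-1}d_r\alpha=0$.
But $L^{i+r-1}$ is injective on $S_r(n-i-r+1)$, so $d_r\alpha=0$.
Such elements generate $S_r$ under $L$, hence $d_r=0$.
Thus $S_\infty=S_2$, which proves (1).

(2) The group $F^2\CH^k(X)$ is the image of a $\Q$-vector space, so it is divisible.
Let $Z$ be a torsion element of it.
Lift $Z$ to $H^k(X,F^2\K^k)$, and let $\zeta$ be the image of the lift in the $\Q$-vector space $H^k(X,F^1\K^k)$.
Then $d\zeta=\beta(\alpha)$ for some integer $d>0$ and some $\alpha\in H^{k-1}(X,\Omega^k)$,
where $\beta$ is the connecting map.
Reducing modulo $F^2\K^k$ gives $\varphi(\alpha)=0$.
Since $S_\infty=S_2$, a nonzero multiple of $\alpha$ lifts to $H^{k-1}(X,\K^k)$.
So $\beta(\alpha)$ is a torsion element of a $\Q$-vector space. Therefore $\zeta=0$ and $Z=0$.
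\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}, part {\rm(3)}]
The space $A^k(X)$ is the term of $S_\infty=S_2$ with $(a,q,j)=(k,k,0)$.
Hence $h^{n-2k}\colon A^k(X)\to A^{n-k}(X)$ is an isomorphism for $2k\leq n$.
The resulting Lefschetz decomposition of $A^k(X)$ is orthogonal for the form $\deg(h^{n-2k}\alpha\alpha')$.
By Lemma \ref{kahler}(2) this form is definite on each summand.
So the pairing $A^k(X)\times A^{n-k}(X)\to\Q$ is perfect.
By Theorem \ref{thm2} it is, up to sign, the intersection number of cycles.
Thus a cycle is numerically trivial exactly when its class in $H^{k,k}$ vanishes, and part (2) completes the proof.
\end{proof}

\end{document}
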